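# Nested dissection in linear time for rough elliptic problems, and optimal ranks for FEM–BEM inverses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, without any rank assumption, that nested dissection with compressed separators is a fast direct solver for elliptic equations with bounded measurable coefficients. In two dimensions, a factorization of relative accuracy ε is computed in O(N log(1/ε)) operations, and is stored and applied in O(N log log(1/ε)). In three dimensions it is stored and applied in O(N log(1/ε)). It is computed in quasilinear time, or in linear time with fast matrix multiplication. We also show that admissible blocks of the inverses of the three classical FEM–BEM coupling matrices have ε-rank O(log^{d−1}(1/ε)) on arbitrary shape-regular meshes, and that this exponent is optimal.

## 1. Introduction

Let $d\in\{2,3\}$. Let $\Omega\subset(0,1)^d$ be a Lipschitz polygon or polyhedron with boundary $\Gamma$ and $\operatorname{diam}\Omega<1$. Let $\kappa$ be a measurable symmetric matrix field with $0<\alpha\le\kappa\le\beta$. On a conforming shape-regular simplicial mesh, $S_h$ denotes the continuous piecewise polynomials of a fixed degree $p\ge1$, with the Lagrange basis.

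Constants depend only on $\Omega,\alpha,\beta,p$ and shape regularity, and, where these occur, on quasi-uniformity and the parameters $\eta,\omega$ below. For $0<\varepsilon\le\frac12$ put
$$L=2+\log(1/\varepsilon).$$

### 1.1 Previous results

**Ranks.** Bebendorf and Hackbusch [4] proved that the Green's function of $-\operatorname{div}\kappa\nabla$ has $\varepsilon$-rank $O(L^{d+1})$ on separated sets. Ma [13] obtained $L^d$. The sharp exponent $d-1$ for the underlying approximation of exact local solutions was obtained in 2026 by Jin (as reported in [9]) and by Hauck, Ma and Peterseim [9].

For inverse FEM matrices on arbitrary shape-regular meshes, Angleitner, Faustmann and Melenk [1] obtain the exponent $d+1$. For FEM–BEM couplings on quasi-uniform meshes, Faustmann, Melenk and Parvizi [6] prove the rank-$r$ block error $h^{-d-2}\exp(-br^{1/\gamma})$. Here $\gamma=2d+1$, $3d+1$ and $6d+1$ for the Bielak–MacCamy, symmetric and Johnson–Nédélec couplings, respectively.

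**Solvers.** The purpose of such bounds is to justify fast direct solvers. Exact nested dissection [7] needs storage $N\log N$ and time $N^{3/2}$ for $d=2$, and storage $N^{4/3}$ and time $N^2$ for $d=3$. Compressing the separators is much faster in practice [5, 10, 16]. Ho and Ying [10] conjectured that this strategy has linear complexity for $d=2$ and quasilinear complexity for $d=3$.

The complexity estimates in these works assume bounds on the ranks. The theorems above do not supply those bounds, because the relevant sets touch and the matrices have been altered by earlier compressions.

To my knowledge, the best proved bounds for an approximate Cholesky factorization with rough coefficients are due to Schäfer, Sullivan and Owhadi [15]. They are $O(N\log^d(N/\varepsilon))$ for storage and $O(N\log^{2d}(N/\varepsilon))$ for time.

### 1.2 New results

**Theorem 1.** Let the mesh be quasi-uniform, and let $A\in\mathbb R^{N\times N}$ be the stiffness matrix of $-\operatorname{div}\kappa\nabla$ on $S_h\cap H^1_0(\Omega)$. From the element matrices, the algorithm of Section 3 computes an invertible matrix $G$, as a product of sparse block-triangular factors, such that
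$$\|G^TAG-I\|_2\le\varepsilon .$$
Up to constants independent of $N$ and $\varepsilon$, the costs are at most:

| | $d=2$ | $d=3$ |
|---|---|---|
| storing $G$; applying $G$, $G^{-1}$ or their transposes | $N\log L$ | $NL$ |
| construction, classical dense algebra | $NL$ | $NL^3\log N$, if $\varepsilon\le(\log N)^{-2}$ |
| construction, fast dense algebra (expected) | $NL^{\omega-2}$ | $NL^{2\omega-3}$ |

Here $\omega<3$ is any number larger than the exponent of matrix multiplication.

We count operations in exact real arithmetic. In the second row, a dense factorization or singular value decomposition of order $m$ is charged $O(m^3)$, as usual. The third row refers to a randomized variant that uses no spectral decomposition and whose output is always correct.

For every right-hand side $f$, the vector $GG^Tf$ approximates $A^{-1}f$ with relative energy error at most $\varepsilon$. For comparison, an optimal multigrid iteration has the bound $O(NL)$ for this task. For $d=2$, each solve in Theorem 1 costs $O(N\log L)$, and with $\omega=2.38$ even the construction costs only $O(NL^{0.38})$.

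The theorem proves the complexity conjectured by Ho and Ying for a variant of their method. We compress in the energy inner product, whereas they use an interpolative decomposition.

For the second result, let $P_h$ be the discontinuous piecewise polynomials of degree $p-1$ on the boundary facets, with a basis of functions supported on single facets. As in [6], index sets $\mathcal I,\mathcal J$ are *$\eta$-admissible* if the supports of their basis functions lie in axis-parallel cubes $B_{\mathcal I},B_{\mathcal J}$ with
$$\min(\operatorname{diam}B_{\mathcal I},\operatorname{diam}B_{\mathcal J})\le\eta\operatorname{dist}(B_{\mathcal I},B_{\mathcal J}).$$

**Theorem 2.** Let the mesh be shape-regular, with no restriction on its grading. Let $\mathbf A$ be the Galerkin matrix on $S_h\times P_h$ of one of the three couplings, or a principal submatrix of it, and assume that $\mathbf A$ is invertible. For the two nonsymmetric couplings assume $\alpha>1/4$, as in [6]. Then the singular values of every admissible block satisfy
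$$\sigma_{r+1}\big(\mathbf A^{-1}|_{\mathcal I\times\mathcal J}\big)\le C\exp\big(-b\,r^{1/(d-1)}\big)\,\|\mathbf A^{-1}\|_2\qquad(r\ge0),\tag{1.1}$$
with constants $C,b>0$. For none of the three couplings can the exponent $1/(d-1)$ be increased.

For $d=3$, the exponents $7,10,19$ of [6] thus all become $2$. The principal submatrices include the Dirichlet FEM matrix and the single-layer BEM matrix. Summing over blocks as in [6] gives an $\mathcal H$-matrix approximation whose error is the right side of (1.1) times $C_{\rm sp}(\text{depth}+1)$.

**Corollary 3.** In the setting of [6] (quasi-uniform meshes, $p=1$), each inverse coupling matrix has an approximation with spectral-norm error $\varepsilon$ that can be stored and applied at cost $O(N\log\log(N/\varepsilon))$ for $d=2$ and $O(N\log(N/\varepsilon))$ for $d=3$.

Theorem 2 and Corollary 3 are existence statements. Rounding errors and the dependence on $\beta/\alpha$ are not studied here.

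## 2. Two tools

From now on distances are measured in the maximum norm, and $B(x,r)$ is the closed cube with centre $x$ and half-side $r$. "Under $m$ conditions" means "on a linear subspace of codimension at most $m$".

By the min–max principle, if a bilinear form has norm at most $\tau$ under a total of $m$ conditions on its two arguments, then at most $m$ of its singular values exceed $\tau$.

The first tool is the determinant argument of Li and Wang [12], which is also the basis of [9].

**Lemma 2.1.** Let $0\le q_0\le\dots\le q_M$ be quadratic forms on a finite-dimensional space, and let $m\ge1$. Suppose that for each $t\ge1$,
$$q_{t-1}\le C_1(q_t-q_{t-1})$$
holds under $m$ conditions, which may depend on $t$. Put $\theta=C_1/(1+C_1)$. Then $q_0\le\theta^{M/2}q_M$ under $2m$ conditions.

*Proof.* Otherwise $q_0-\theta^{M/2}q_M$ is positive definite on a subspace $Y$ of dimension $2m$. All $q_t$ are then positive definite on $Y$. On $Y$, the eigenvalues of $q_{t-1}$ relative to $q_t$ are at most $1$, and at least $m$ of them are at most $\theta$. Hence $\det_Yq_0\le\theta^{mM}\det_Yq_M$. But the choice of $Y$ gives $\det_Yq_0>\theta^{mM}\det_Yq_M$. ∎

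The second tool concerns the nodal interpolation $I_h$. If $u\in S_h$ and $0\le\chi\le1$ is Lipschitz, then on every element $T$,
$$\|\nabla I_h(\chi u)\|_{L^2(T)}\lesssim\|\nabla u\|_{L^2(T)}+\operatorname{Lip}(\chi)\|u\|_{L^2(T)}.\tag{2.1}$$
To see this, fix $x\in T$, write $I_h(\chi u)=\chi(x)u+I_h((\chi-\chi(x))u)$, and apply an inverse inequality to the last term.

## 3. The algorithm

In Sections 3–5 the mesh is quasi-uniform of width $h$. We may assume that $h$ is small, so that $N\simeq h^{-d}$. Let $V=S_h\cap H_0^1(\Omega)$, with functions extended by zero to $\mathbb R^d$. Put
$$a(u,v)=\int_\Omega\kappa\nabla u\cdot\nabla v,\qquad |v|_D^2=\int_{D\cap\Omega}\kappa\nabla v\cdot\nabla v,\qquad |v|=|v|_\Omega .$$
Orthogonality always refers to $a$. A *node* is a Lagrange node not on $\Gamma$.

### 3.1 Geometry

Choose $J$ with $4h\le2^{-J}<8h$, and put $H_\ell=2^{\ell-J}$. For $0\le\ell\le J$, the cubes of level $\ell$ are the half-open dyadic cubes of side $H_\ell$ in $[0,1)^d$. Let $\Omega_Q$ be the union of the closed elements with barycentre in $Q$. Let $Q^+$ be the union of the sets $\Omega_{Q'}$ over all cubes $Q'$ of the same level whose closures meet $\overline Q$.

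At level $\ell$, the *type* of a node $x$ is $\{Q:x\in\Omega_Q\}$. The *skeleton* $\Sigma_\ell$ consists of the nodes whose type contains at least two cubes. It is partitioned into *classes* of nodes of equal type. A class is a *face* if its type consists of two cubes with a common $(d-1)$-dimensional side.

The classes that are not faces lie within distance $h$ of the $(d-2)$-dimensional cells of the grid. Thus each $\Omega_Q$ contains $O(2^{(d-1)\ell})$ skeleton nodes, of which $O(2^{(d-2)\ell})$ do not belong to faces.

At level $-1$ we let the elements play the role of the sets $\Omega_Q$. We let $\Sigma_{-1}$ consist of all nodes, each forming its own class. At all levels $\operatorname{diam}\Omega_Q\le2H_\ell$, and each class is a union of classes of any lower level.

Call a subspace $U\subset V$ *local at level $\ell$* if:

1. restriction to $\Sigma_\ell$ maps $U$ bijectively onto a direct sum $\bigoplus_cX_c$, where $c$ runs over the classes and $X_c$ is a subspace of $\mathbb R^c$;
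2. whenever $v\in U$ vanishes on $\Sigma_\ell\cap\Omega_Q$, it vanishes on $\Omega_Q$.

Bases of the $X_c$ give coordinates on $U$. The matrix $A_Q$ of $|\cdot|^2_{\Omega_Q}$ involves only the coordinates of the classes in $\Omega_Q$.

If $U$ is local at level $j\le\ell$ and $Q$ has level $\ell$, then
$$v\in U,\quad v=0\text{ on }\Sigma_\ell\cap\Omega_Q\quad\Longrightarrow\quad 1_{\Omega_Q}v\in U.\tag{3.1}$$
Indeed, keep the values of $v$ on the level-$j$ classes in $\Omega_Q$, set the others to zero, and use property 2. We write $U(Q)$ for the space of the functions $1_{\Omega_Q}v$ obtained in this way.

### 3.2 One level

Set
$$\tau_\ell=c_0\,\varepsilon\,(\ell+1)^{-2},$$
where $c_0\in(0,1)$ is a small constant depending only on $d$. Start with $V_{-1}=V$. For $\ell=0,\dots,J$, given $V_{\ell-1}$ local at level $\ell-1$, perform two steps.

**Elimination.** Let $Y_\ell$ be the orthogonal complement of $\bigoplus_QV_{\ell-1}(Q)$ in $V_{\ell-1}$, where $Q$ runs over level $\ell$. By (3.1), $Y_\ell$ is local at level $\ell$. Its matrix $A_Q$ is obtained by adding the matrices of the children of $Q$ and taking a Schur complement.

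**Compression.** For a face $F$ of type $\{Q_1,Q_2\}$, put $P_F=Q_1^+\cup Q_2^+$ and
$$Y_F=\{v\in Y_\ell:v=0\text{ on }\Sigma_\ell\setminus F\},\qquad Z_F=\{v\in Y_\ell:v=0\text{ on }F\}.$$
Functions in $Y_F$ are supported in $\Omega_{Q_1}\cup\Omega_{Q_2}$.

Consider $a$ on $Y_F\times Z_F$, with the norms $|\cdot|$ and $|\cdot|_{P_F}$, the latter taken modulo its kernel. Let $e_i$ be an orthonormal basis of $Y_F$ of singular vectors, with singular values $s_i\in[0,1]$. These are computed from the boundedly many matrices $A_Q$ belonging to $P_F$.

Choose a subspace $W_F\subset Y_F$ such that every $w=\sum w_ie_i\in W_F$ satisfies
$$w_i=0\ \text{ if }s_i=1,\qquad\sum_{s_i<1}\frac{s_i^2}{1-s_i^2}\,w_i^2\le\tau_\ell^2|w|^2.\tag{3.2}$$
The standard choice is $W_F=\operatorname{span}\{e_i:s_i\le\tau_\ell/2\}$. Sections 3 and 4 use only (3.2).

Let $Y_F'$ be the orthogonal complement of $W_F$ in $Y_F$. Let $V_\ell$ consist of the $v\in Y_\ell$ with $v|_F\in Y'_F|_F$ for every face $F$. It is local at level $\ell$, and its matrices $A_Q$ are restrictions of those of $Y_\ell$.

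The two steps give
$$V_{\ell-1}=\bigoplus_QV_{\ell-1}(Q)\ \oplus\ \bigoplus_FW_F\ \oplus\ V_\ell.\tag{3.3}$$
If a function vanishes on a class of level $\ell$, so do all its components in (3.3).

Since $\Sigma_J=\emptyset$, we end with $V_J=0$. Let the columns of $G$ be the nodal vectors of orthonormal bases of all the spaces $V_{\ell-1}(Q)$ and $W_F$. We store $G$ as the product of the local coordinate changes: one block-triangular elimination per cube and one change of basis per face.

### 3.3 Accuracy

**Lemma 3.1.** For $w\in W_F$ and $v\in Y_F'+Z_F$ we have $|a(w,v)|\le\tau_\ell|w|\,|v|_{P_F}$.

*Proof.* Write $v=y'+z$ with $y'\in Y_F'$ and $z\in Z_F$. Let $z_i$ be the coordinates of $z$ in the singular basis of $Z_F$, padding the $s_i$ with zeros if necessary. The projection of $z$ onto $Y_F$ is $\sum s_iz_ie_i$, so
$$|v|_{P_F}^2\ge\min_{y\in Y_F}|z-y|^2_{P_F}=\sum(1-s_i^2)z_i^2.$$
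Since $a(w,v)=a(w,z)=\sum s_iw_iz_i$, the claim follows from (3.2) and Cauchy–Schwarz. ∎

Let $\Pi_j:V\to V_j$ be the projection obtained by applying (3.3) for $\ell=0,\dots,j$, with $\Pi_{-1}$ the identity.

**Lemma 3.2.** If $c_0$ is small enough, then $\|G^TAG-I\|_2\le\varepsilon$. Moreover:

- (a) $|\Pi_jv|\le2|v|$;
- (b) if $v$ vanishes on a class of level at least $j$, so does $\Pi_jv$;
- (c) $(\Pi_jv)(x)$ depends only on the nodal values of $v$ in $B(x,2H_j)$.

*Proof.* Decompose $v_{\ell-1}\in V_{\ell-1}$ as $\sum u_Q+\sum w_F+v_\ell$ according to (3.3). Each $u_Q$ is orthogonal to all other components. Lemma 3.1 bounds $a(w_F,v_\ell)$, and also $a(w_F,w_{F'})$ for $F'\ne F$. The latter vanishes unless $F$ and $F'$ share a cube, and the patches $P_F$ have bounded overlap. Hence
$$|v_{\ell-1}|^2=\sum_Q|u_Q|^2+(1+\vartheta)\Big(\sum_F|w_F|^2+|v_\ell|^2\Big),\qquad|\vartheta|\le C_d\tau_\ell.\tag{3.4}$$
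Choose $c_0$ so that $C_d\sum_\ell\tau_\ell\le\varepsilon/2$. Then all products of the factors $1\pm C_d\tau_\ell$ over distinct levels lie in $[1-\varepsilon,1+\varepsilon]$. Iterating (3.4) proves the bound on $G$, and also (a).

Statement (b) follows from the remark after (3.3). By (b) and locality of $V_j$, the restriction of $\Pi_jv$ to a level-$j$ set $\Omega_Q$ depends only on the nodal values in $\Omega_Q$. This gives (c). ∎

## 4. The ranks met by the algorithm

**Proposition 4.1.** Let $F$ be a face of level $\ell$. Put $n=2^\ell$ and $L_\ell=L+\log(\ell+1)$. If $c_0$ is small enough, the number of $s_i>\tau_\ell/4$ is at most
$$k_\ell=\Big\lceil C\,n^{d-2}L_\ell\Big(2^{(\varepsilon(\ell+1)^2)^{1/3}}+(3-d)\log_+\frac nL\Big)\Big\rceil .$$

The difficulty is that the tolerances must be summable, so earlier compressions are less accurate than the present one. We show that they affect the $s_i$ only to second order. This lets us undo all of them above some very low level $j$. The remaining ones are treated exactly, as part of the discretization, by means of $\Pi_j$.

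*Proof.* Put $D=\Omega_{Q_1}\cup\Omega_{Q_2}$ and
$$j=\big\lceil(\varepsilon(\ell+1)^2)^{1/3}\big\rceil-2 .$$
Then $-1\le j<\ell$, and
$$\nu:=\sum_{j<i<\ell}\tau_i^2\le2c_0^2\varepsilon^2(j+2)^{-3}\le2c_0\tau_\ell.\tag{4.1}$$

**Step 1: undoing the compressions above level $j$.** For $y\in Y_\ell$ and $i<\ell$, let $E_iy$ be $y$ minus its orthogonal projection onto $\bigoplus_QV_i(Q)$, where $Q$ runs over level $\ell$. Then $E_iy\in V_i$ agrees with $y$ on $\Sigma_\ell$, and $|E_iy|_{\Omega_Q}\le|y|_{\Omega_Q}$ for every $Q$. Also $E_{\ell-1}y=y$. We claim that
$$|y-E_jy|^2_{\Omega_Q}\le C_d\,\nu\,|y|_{Q^+}^2.\tag{4.2}$$

Fix $Q$ and $j<i<\ell$. By (3.1), the function $e=1_{\Omega_Q}(E_iy-E_{i-1}y)$ lies in $V_{i-1}(Q)$. It is therefore orthogonal to $E_{i-1}y$, so
$$|e|^2=a(E_iy,e)=|E_iy|_{\Omega_Q}^2-|E_{i-1}y|_{\Omega_Q}^2.\tag{4.3}$$

Decompose $e$ by (3.3) at level $i$. The eliminated components are orthogonal to $E_iy\in V_i$. The $V_i$-component lies in $V_i(Q)$, so it is orthogonal to $E_iy$ as well. There remain components $w_{F'}$ on level-$i$ faces whose two cubes lie in $Q$, and $\sum|w_{F'}|^2\le2|e|^2$ by (3.4).

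The patches of these faces lie in $Q^+$, so Lemma 3.1 gives
$$|e|^2\le\tau_i\sum_{F'}|w_{F'}|\,|E_iy|_{P_{F'}}\le C_d\,\tau_i\,|e|\,|y|_{Q^+}.$$
Thus $|e|^2\le C_d\tau_i^2|y|^2_{Q^+}$. Now sum (4.3) over $i$. The sum telescopes to $|y|^2_{\Omega_Q}-|E_jy|^2_{\Omega_Q}=|y-E_jy|_{\Omega_Q}^2$, which proves (4.2).

For $w_0\in Y_F$ and $z_0\in Z_F$, put $w=E_jw_0$ and $z=E_jz_0$. Both $w_0$ and $w$ are supported in $D$. Orthogonality, (4.2) and (4.1) give
$$|a(w_0,z_0)-a(w,z)|=|a(w_0-w,z_0-z)|\le C_d\,\nu\,|w_0|\,|z_0|_{P_F}\le\tfrac18\tau_\ell|w_0|\,|z_0|_{P_F}$$
for small $c_0$. It remains to prove
$$|a(w,z)|\le\tfrac18\tau_\ell\,|w|\,|z|_{P_F}\tag{4.4}$$
under $k_\ell$ conditions.

We use only the following facts. Both $w$ and $z$ lie in $V_j$. The function $w$ vanishes on $\Sigma_\ell\setminus F$, and $z$ vanishes on $F$. Finally, by (3.1),
$$a(w,v)=0\quad\text{for all }v\in V_j\text{ vanishing on }\Sigma_\ell\cap D.\tag{4.5}$$

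**Step 2: decay away from $F$.** Let $M\ge1$ be an integer, and put $\rho=20MH_j$ and $R=\Pi_jI_h$. Suppose that $r\ge\rho$ and that $B(x,2r)$ contains no node of $F$. We claim that, under $O(M^{d-1})$ conditions on $w$,
$$|w|_{B(x,r)}\le e^{-cM}|w|_{B(x,2r)}.\tag{4.6}$$

Put $\delta=r/M$ and fix $t\in\{1,\dots,M\}$. Write $B_s=B(x,r+(t-1+s)\delta)$ and $S=B_1\setminus B_0$. Choose cutoffs $\chi,\chi'$ with values in $[0,1]$ and Lipschitz constants $O(1/\delta)$ such that

- $\chi=1$ on $B_{0.6}$ and $\chi=0$ outside $B_{0.8}$;
- $\chi'=0$ on $B_{0.2}$ and $\chi'=\chi$ outside $B_{0.4}$.

Let $v=R(\chi w)$. Since $\chi w$ vanishes on $\Sigma_\ell$, Lemma 3.2(b) and (4.5) give $a(w,v)=0$.

We have $2H_j\le\delta/10$. By Lemma 3.2(c), $v$ therefore equals $w$ on $B_{0.5}$, equals $R(\chi'w)$ outside $B_{0.5}$, and vanishes outside $B_1$. With Lemma 3.2(a) and (2.1) we obtain
$$|w|_{B_0}^2\le|w|_S\,|R(\chi'w)|\lesssim|w|_S\big(|w|_S+\delta^{-1}\|w\|_{L^2(S)}\big).$$

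The shell $S$ is tiled by $O(M^{d-1})$ cubes of side $\delta$. If $w$ has mean zero on each of them, Poincaré's inequality gives $|w|_{B_0}^2\lesssim|w|_S^2$. Lemma 2.1, applied to $q_t(w)=|w|^2_{B(x,r+t\delta)}$, proves (4.6).

**Step 3: a Whitney cover.** Let $F^\circ=\overline Q_1\cap\overline Q_2$, and let $\mathcal R$ be the boundary of the box $\overline Q_1\cup\overline Q_2$. The nodes of $F$ lie within distance $h$ of $F^\circ$. Every other node of $\Sigma_\ell\cap D$ has a third cube in its type, and so lies within distance $h$ of $\mathcal R$. Put
$$r(x)=\tfrac18\operatorname{dist}(x,F^\circ),\qquad\mathcal R'=\{x\in\mathcal R:r(x)\ge\rho\}.$$
The set $\mathcal R'$ may be empty.

Choose a maximal family of points $x_i\in\mathcal R'$ such that the cubes $B(x_i,r_i/20)$, with $r_i=r(x_i)$, are disjoint. Put $B^i=B(x_i,r_i)$. Since $r(\cdot)$ is $\frac18$-Lipschitz and $\rho\le r_i\le H_\ell/8$, the following hold:

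- The cubes $B(x_i,r_i/8)$ cover $\mathcal R'$. Hence the cubes $B(x_i,r_i/4)$ cover its $h$-neighbourhood.
- The cubes $B(x_i,2r_i)$ contain no node of $F$. Intersecting ones have comparable radii, and their overlap is bounded.
- $B^i\cap\Omega\subset P_F$.

Consequently there are functions $0\le\phi_i\le1$, supported in $B(x_i,r_i/2)$, with $\operatorname{Lip}\phi_i\lesssim1/r_i$ and with $\sum\phi_i=1$ on the $h$-neighbourhood of $\mathcal R'$.

Impose (4.6) for every pair $(x_i,r_i)$. Require $z$ to have mean zero on every $B^i$, and to vanish at all nodes within distance $h$ of $\mathcal R\setminus\mathcal R'$.

Then $z-\sum I_h(\phi_iz)$ vanishes on $\Sigma_\ell\cap D$. By Lemma 3.2(b), so does $z-\sum R(\phi_iz)\in V_j$. Each $R(\phi_iz)$ is supported in $B^i$. By Lemma 3.2(a), (2.1) and Poincaré's inequality, $|R(\phi_iz)|\lesssim|z|_{B^i}$. Hence (4.5) and (4.6) give
$$|a(w,z)|=\Big|\sum_ia(w,R(\phi_iz))\Big|\lesssim\sum_i|w|_{B^i}|z|_{B^i}\lesssim e^{-cM}|w|\,|z|_{P_F}.$$
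For a suitable $M\simeq L_\ell$ with $M\ge L$, this is (4.4).

**Step 4: counting the conditions.** The part of $\mathcal R$ within distance $t$ of $F^\circ$ has surface measure $O(H_\ell^{d-2}t)$. The number of nodal conditions is therefore
$$O(n^{d-2}\rho/h)=O(n^{d-2}M2^j).$$
For the same reason, there are $O((H_\ell/t)^{d-2})$ indices $i$ with $t\le r_i<2t$. Summing over dyadic $t$ between $\rho$ and $H_\ell$ gives $O(1+\log_+(n/M))$ cubes for $d=2$, and $O(n/M)$ cubes for $d=3$. Each cube contributes $O(M^{d-1})$ conditions. The total is at most $k_\ell$. ∎

## 5. Proof of Theorem 1

Accuracy was proved in Lemma 3.2.

### 5.1 Operation count

Level $\ell$ has $O(Nn^{-d})$ cubes and faces, where $n=2^\ell$. Each is processed with a bounded number of dense operations, on matrices assembled from boundedly many matrices of level $\ell-1$. By Proposition 4.1 and Section 3.1, these have order
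$$m_\ell\lesssim\min(n^{d-1},k_\ell).$$
All costs are thus bounded by a constant times $N\sum_\ell n^{-d}m_\ell^q$. Here $q=2$ for storage and application, $q=3$ for the classical construction, and $q=\omega$ for the variant of Section 5.2.

The levels with $n\le L$ contribute
$$\sum_{n=2^\ell\le L}n^{q(d-1)-d}\lesssim\begin{cases}\log L,&d=q=2,\\ L^{q(d-1)-d},&\text{otherwise.}\end{cases}$$

For the other levels, write $n=2^sL$ with $s>0$. Then $L_\ell\lesssim(1+s)L$ and $\varepsilon(\ell+1)^2\lesssim(1+s)^2$. For each fixed $\gamma>0$ we thus have $k_\ell\lesssim n^{d-2}L\,2^{\gamma s}$, and
$$n^{-d}m_\ell^q\lesssim L^{q(d-1)-d}\;2^{s(q(d-2+\gamma)-d)}.$$
Unless $d=q=3$, the last exponent is negative for small $\gamma$. These levels then contribute $O(L^{q(d-1)-d})$ in total.

If $d=q=3$ and $\varepsilon\le(\log N)^{-2}$, then $\varepsilon(\ell+1)^2\lesssim1$ and $L_\ell\lesssim L$ at every level. Hence $k_\ell\lesssim nL$, and each of the $O(\log N)$ levels costs $O(NL^3)$.

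### 5.2 The fast variant

Products, Cholesky factors, kernels, ranges and pseudoinverses can be computed in matrix multiplication time by block elimination [3, 11]. It remains to achieve (3.2) without a spectral decomposition.

Let $m=\dim Y_F$ and $k=\max(2,k_\ell)$. If $m\le2k$, take $W_F=0$. Otherwise choose orthonormal coordinates on $Y_F$. The matrix of $|\cdot|^2_{P_F}$ then has the form $\left(\begin{smallmatrix}I&E\\E^T&Z\end{smallmatrix}\right)$, and $K=EZ^+E^T$ has the eigenpairs $(s_i^2,e_i)$.

Put $K_1=K(I-K)^+$. Condition (3.2) says that $W_F\perp\ker(I-K)$ and that $w^TK_1w\le\tau_\ell^2w^Tw$ on $W_F$. By Proposition 4.1,
$$\dim\ker(I-K)\le k,\qquad\sigma_{k+1}(K_1)\le\tau_\ell^2/15.$$

Draw a standard Gaussian $m\times2k$ matrix $\Xi$, and let $P$ be the orthogonal projector onto the range of $K_1^{2t+1}\Xi$. By [8, Theorem 1.2],
$$\mathbb E\,\|(I-P)K_1\|_2\le\Big(1+4\sqrt{2m/(k-1)}\Big)^{1/(2t+1)}\sigma_{k+1}(K_1).$$
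For $t=\lceil\log m\rceil$ the prefactor is at most $2$.

Take $W_F=(\ker(I-K)+\operatorname{ran}P)^\perp$. By Markov's inequality, $\tau_\ell^2I-K_1$ is positive definite on $W_F$ with probability at least $13/15$. Test this by a Cholesky factorization, and repeat the draw if the test fails.

The result satisfies (3.2) and has $\dim Y_F'\le3k$. The expected cost is $O(m_\ell^\omega)$, since the strict inequality in the choice of $\omega$ absorbs the logarithmic factor. ∎

## 6. Proof of the bound (1.1)

### 6.1 A local form of the couplings

We use the conventions of [6]. The single- and double-layer potentials are $\widetilde{\mathsf V},\widetilde{\mathsf K}$, and the boundary integral operators are $\mathsf V,\mathsf K,\mathsf K',\mathsf W$. Brackets $\langle\cdot,\cdot\rangle$ denote the pairing on $\Gamma$. For $\lambda\in\{0,1\}$ put
$$a_\lambda(u,\varphi;\psi,\zeta)=(\kappa\nabla u,\nabla\psi)_\Omega-\langle\varphi,\psi\rangle+\langle(\tfrac12-\mathsf K)u+\mathsf V\varphi,\zeta\rangle+\lambda\langle\mathsf Wu+(\tfrac12+\mathsf K')\varphi,\psi\rangle .$$
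The Johnson–Nédélec form is $a_0$ and the symmetric form is $a_1$. The Bielak–MacCamy form is the transpose of $a_0$. Since (1.1) is invariant under transposition, it suffices to treat $a_\lambda$.

Following an idea of Sayas [14], we regard the potentials as unknowns in the whole space. Let $\mathcal D=\{U\in H^1_{\rm loc}(\mathbb R^d):\nabla U\in L^2\}$. By the jump relations, $\mathcal Nu:=1_\Omega u+\widetilde{\mathsf K}u$ lies in $\mathcal D$ and has trace $(\frac12+\mathsf K)u$. If $\int_\Gamma\varphi=0$, then $\widetilde{\mathsf V}\varphi\in\mathcal D$ too. For such $\varphi$ and all $\Psi\in\mathcal D$,
$$(\nabla\mathcal Nu,\nabla\Psi)_{\mathbb R^d}=(\nabla u,\nabla\Psi)_\Omega,\qquad(\nabla\widetilde{\mathsf V}\varphi,\nabla\Psi)_{\mathbb R^d}=\langle\varphi,\Psi\rangle.\tag{6.1}$$
For test functions $\Psi$ this is Green's formula. It extends by density in the seminorm $\|\nabla\Psi\|_{L^2}$.

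For $\mathbf v=(u,U)$ and $\mathbf z=(\psi,\Psi)$ in $S_h\times\mathcal D$, define $[\mathbf v]=(u-U)|_\Gamma$ and
$$|\mathbf v|_D^2=\|\nabla u\|^2_{L^2(D\cap\Omega)}+\|\nabla U\|_{L^2(D)}^2,$$
$$\mathfrak b(\mathbf v,\mathbf z)=(\kappa\nabla u,\nabla\psi)_\Omega+(\nabla U,\nabla\Psi)_{\mathbb R^d}-(\nabla u,\nabla\Psi)_\Omega+\lambda(\nabla(u-U),\nabla\psi)_\Omega .$$
The integrand of $\mathfrak b$ is bounded and coercive *pointwise*. On $\Omega$, its quadratic form is at least $\alpha|\nabla u|^2+|\nabla(u-U)|^2$ if $\lambda=1$. If $\lambda=0$ it is at least $\alpha|\nabla u|^2-\nabla u\cdot\nabla U+|\nabla U|^2$, which is positive definite for $\alpha>1/4$.

The identity
$$a_\lambda(u,\varphi;\psi,\zeta)=\mathfrak b(\mathbf v,\mathbf z)-\langle\varphi,[\mathbf z]\rangle+\langle\zeta,[\mathbf v]\rangle\tag{6.2}$$
holds in each of the following two cases:

- **(P)** $\int_\Gamma\varphi=0$, $U=\mathcal Nu-\widetilde{\mathsf V}\varphi$, and $\Psi$ is arbitrary.
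- **(D)** $\int_\Gamma\zeta=0$, $\Psi=\lambda\mathcal N\psi+\widetilde{\mathsf V}\zeta$, and $U$ is arbitrary.

In case (P), the terms containing $\Psi$ cancel by (6.1). The function $u-U$ is harmonic in $\Omega$, with trace $(\frac12-\mathsf K)u+\mathsf V\varphi$ and normal derivative $\mathsf Wu+(\frac12+\mathsf K')\varphi$. Green's formula gives (6.2).

In case (D), the terms containing $U$ cancel. The trace of $\Psi$ is $\lambda(\frac12+\mathsf K)\psi+\mathsf V\zeta$. The function $\Psi-\lambda\psi$ is harmonic in $\Omega$, with normal derivative $-\lambda\mathsf W\psi+(\frac12+\mathsf K')\zeta$. Again Green's formula gives (6.2).

### 6.2 A cutoff that commutes with the coupling

Let $0\le\chi\le1$ be Lipschitz. For a boundary facet $e$ with barycentre $x_e$ and diameter $h_e$, put $\chi_e=\chi(x_e)$. For $\zeta\in P_h$, define $\hat\zeta$ by $\hat\zeta|_e=\chi_e\zeta|_e$. Given $\mathbf v=(u,U)$, put
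$$g_e=\big(I_h((\chi-\chi_e)u)-(\chi-\chi_e)U\big)\big|_e .$$

Since $\Omega$ is Lipschitz and the mesh is shape-regular, there is a small $c>0$ such that the cubes $B(x_e,ch_e)$ are pairwise disjoint and each meets $\Gamma$ only in $e$. Let $\mu_e$ be a scaled nonnegative bump on this cube, multiplied by a polynomial of degree $p-1$ in the tangential variables. The polynomial is determined by requiring $\mu_e-g_e$ to be $L^2(e)$-orthogonal to all polynomials of degree $p-1$.

Let $T$ be the element containing $e$. Scaling and the trace inequality give
$$\|\nabla\mu_e\|_{L^2}\lesssim h_e^{-1/2}\|g_e\|_{L^2(e)}\lesssim\operatorname{Lip}(\chi)\big(\|u\|_{L^2(T)}+\|U\|_{L^2(T)}+h_e\|\nabla U\|_{L^2(T)}\big).\tag{6.3}$$

Define the linear operator
$$\mathcal C\mathbf v=\Big(I_h(\chi u),\ \chi U+\sum_e\mu_e\Big).$$
On $e$ we have $[\mathcal C\mathbf v]=\chi_e[\mathbf v]+g_e-\mu_e$. Therefore
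$$\langle\zeta,[\mathcal C\mathbf v]\rangle=\langle\hat\zeta,[\mathbf v]\rangle\qquad(\zeta\in P_h).\tag{6.4}$$

**Lemma 6.1.** Let $0<\delta\le r$, $B_s=B(x,r+s\delta)$ and $S=B_1\setminus B_0$. Suppose that $\chi$ is constant on $B_{0.4}$, constant outside $B_{0.6}$, and $\operatorname{Lip}\chi\lesssim1/\delta$. Then, under $O((r/\delta)^{d-1})$ conditions on $\mathbf v$,
$$\mathcal C\mathbf v=\chi\mathbf v\ \text{ outside }S,\qquad|\mathcal C\mathbf v|_S\lesssim|\mathbf v|_S.$$

*Proof.* Call an element *cut* if $\chi$ is not constant on it, and *large* if its diameter exceeds $\delta/10$. On an uncut element, $I_h(\chi u)=\chi u$, and $\mu_e=0$ for its boundary facets.

Shrinking a large cut element about one of its points in the closure of $B_{0.6}\setminus B_{0.4}$ shows that it occupies volume $\gtrsim\delta^d$ in $S$. There are thus $O((r/\delta)^{d-1})$ large cut elements. On each of them require $u=0$, and require $\mu_e=0$ for its boundary facets.

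The remaining cut elements lie in the closure $S'$ of $B_{0.7}\setminus B_{0.3}$, and their bumps lie in $S$. This proves the first assertion. By (2.1) and (6.3),
$$|\mathcal C\mathbf v|_S\lesssim|\mathbf v|_S+\delta^{-1}\big(\|u\|_{L^2(S'\cap\Omega)}+\|U\|_{L^2(S')}\big).$$

A Lipschitz domain has a constant $\Lambda\ge1$ such that
$$\|u\|_{L^2(\Omega\cap B(y,t))}\lesssim t\,\|\nabla u\|_{L^2(\Omega\cap B(y,\Lambda t))}$$
whenever $u$ has integral zero over $\Omega\cap B(y,t)$. Cover $S'$ by $O((r/\delta)^{d-1})$ grid cubes of half-side $\delta/(10\Lambda)$. Require $U$ and $1_\Omega u$ to have integral zero on each of them. The $\Lambda$-fold enlargements of these cubes lie in $S$ and have bounded overlap, so the second assertion follows. ∎

### 6.3 Conclusion

Let $f$ and $g$ be vectors supported in $\mathcal J$ and $\mathcal I$, respectively. Let $\mathbf x=\mathbf A^{-1}f$ and $\mathbf y=\mathbf A^{-T}g$ represent $(u,\varphi)$ and $(\psi,\zeta)$. Impose the two conditions $\int_\Gamma\varphi=\int_\Gamma\zeta=0$. Define $\mathbf v$ by (P) and $\mathbf z$ by (D).

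By (6.2), $\mathfrak b(\mathbf v,\mathbf v)=\mathbf x^T\mathbf A\mathbf x$ and $\mathfrak b(\mathbf z,\mathbf z)=\mathbf y^T\mathbf A\mathbf y$. Hence
$$|\mathbf v|^2_{\mathbb R^d}\lesssim\|\mathbf A^{-1}\|_2\|f\|_2^2,\qquad|\mathbf z|^2_{\mathbb R^d}\lesssim\|\mathbf A^{-1}\|_2\|g\|_2^2.\tag{6.5}$$

The map $(u,\varphi)\mapsto(I_h(\chi u),\hat\varphi)$ has a diagonal matrix $D_\chi$, so it acts on the index set of any principal submatrix. By (6.4), the boundary terms of (6.2) cancel in both of the following identities:
$$(D_\chi\mathbf x)^Tf=\mathfrak b(\mathbf v,\mathcal C\mathbf v),\tag{6.6}$$
$$g^TD_\chi\mathbf x-(D_\chi\mathbf y)^Tf=\mathfrak b(\mathcal C\mathbf v,\mathbf z)-\mathfrak b(\mathbf v,\mathcal C\mathbf z).\tag{6.7}$$

Suppose that $B(x,2t)$ misses $B_{\mathcal J}$. Divide $B(x,2t)\setminus B(x,t)$ into $M$ shells of equal thickness. For each shell $S=B_1\setminus B_0$, take $\chi$ as in Lemma 6.1, equal to $1$ inside and $0$ outside. The left side of (6.6) then vanishes. Pointwise coercivity and Lemma 6.1 give $|\mathbf v|_{B_0}^2\lesssim|\mathbf v|_S^2$ under $O(M^{d-1})$ conditions. By Lemma 2.1,
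$$|\mathbf v|_{B(x,t)}\le e^{-cM}|\mathbf v|_{\mathbb R^d}\quad\text{under }O(M^{d-1})\text{ conditions on }f.\tag{6.8}$$

Now let $\Delta=\operatorname{dist}(B_{\mathcal I},B_{\mathcal J})$. Let $S$ be the shell of points at distance between $\Delta/3$ and $2\Delta/3$ from the smaller of the two cubes. By admissibility, $S$ is covered by $O(1)$ cubes $B(x,\Delta/7)$ centred in $S$, and (6.8) applies to each of them.

Take $\chi$ as in Lemma 6.1 for this shell, with $\chi=1$ on $B_{\mathcal I}$ and $\chi=0$ on $B_{\mathcal J}$. Impose the $O(1)$ conditions of that lemma on $\mathbf v$ and on $\mathbf z$. The left side of (6.7) is $g^T\mathbf A^{-1}f$, and the integrands on the right cancel outside $S$. With (6.8) and (6.5),
$$|g^T\mathbf A^{-1}f|\lesssim|\mathbf v|_S\,|\mathbf z|_S\lesssim e^{-cM}\|\mathbf A^{-1}\|_2\|f\|_2\|g\|_2$$
under $O(M^{d-1})$ conditions. Taking $M\simeq r^{1/(d-1)}$ proves (1.1) for large $r$. For bounded $r$ it follows by enlarging $C$. ∎

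## 7. Sharpness, and proof of Corollary 3

In this section $p=1$, the meshes are quasi-uniform, and $\mathbf A$ is a full coupling matrix. The three discretizations are uniformly stable and quasi-optimal in $H^1(\Omega)\times H^{-1/2}(\Gamma)$ [2]. In that norm, a discrete pair with coefficient vector $\mathbf x$ has size $\gtrsim h^{d/2}\|\mathbf x\|_2$. Hence
$$\|\mathbf A^{-1}\|_2\lesssim h^{-d}.\tag{7.1}$$

**Sharpness in Theorem 2.** Take $\kappa=I$. Fix two small, well-separated closed Euclidean balls $O_1,O_2\subset\Omega$. Let $\mathcal I,\mathcal J$ index the hat functions whose supports meet them. These sets are admissible for small $h$.

The Galerkin solution operator $\mathcal G_h:L^2(O_2)\to L^2(O_1)$ is $\mathbf A^{-1}|_{\mathcal I\times\mathcal J}$ composed with two maps of norm $O(h^{d/2})$. By (7.1),
$$\sigma_{r+1}(\mathcal G_h)\lesssim\sigma_{r+1}\big(\mathbf A^{-1}|_{\mathcal I\times\mathcal J}\big)\big/\|\mathbf A^{-1}\|_2 .$$
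As $h\to0$, $\mathcal G_h$ converges strongly to the Newton potential $\mathcal G$, which solves the transmission problem with zero jumps. (For $d=2$, see the radiation condition in [6, Remark 2.1].) Singular values are lower semicontinuous under strong convergence. It therefore suffices to show that
$$\sigma_{r+1}(\mathcal G)\ge c\exp\big(-Cr^{1/(d-1)}\big).\tag{7.2}$$

Place the origin at the centre of $O_2$ and apply the inversion $x^*=x/|x|^2$, with Euclidean norms. The image of $O_1$ is a ball, and the image of $O_2$ contains a bounded spherical shell concentric with that ball. Restrict the operator to these two sets. Since $|x^*-y^*|=|x-y|/(|x||y|)$, the transformed operator is again the Newton potential. This holds up to multiplication on both sides by functions bounded above and below and, for $d=2$, up to an operator of rank two.

Between a ball and a concentric shell, the expansion of the Newton kernel in spherical harmonics is a singular value decomposition. Its singular values of degree $k\ge1$ are at least $ce^{-Ck}$, and there are $\simeq k^{d-1}$ harmonics of degree at most $k$. This proves (7.2), and completes the proof of Theorem 2. ∎

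**Proof of Corollary 3.** Put the interior FEM unknowns in block 1 and all other unknowns in block 2. Then $\mathbf A_{11}=A$ is the Dirichlet matrix, the blocks $\mathbf A_{12}$ and $\mathbf A_{21}$ are sparse, and
$$\mathbf A^{-1}=\begin{pmatrix}A^{-1}&0\\0&0\end{pmatrix}+\begin{pmatrix}-A^{-1}\mathbf A_{12}\\I\end{pmatrix}(\mathbf A^{-1})_{22}\begin{pmatrix}-\mathbf A_{21}A^{-1}&I\end{pmatrix}.$$
All factors have norms bounded by a power of $N$. It suffices to approximate $A^{-1}$ and $(\mathbf A^{-1})_{22}$ to accuracy $\varepsilon N^{-C}$. Put $L'=2+\log(N/\varepsilon)$. Theorem 1 handles $A^{-1}$ within the stated cost.

The block $(\mathbf A^{-1})_{22}$ has order $O(h^{1-d})$. For $d=2$, store it densely, at cost $O(N)$. For $d=3$ and $L'h\ge1$, dense storage costs $O(h^{-4})=O(NL')$.

In the remaining case, use the standard octree block partition with leaves of side $\simeq L'h$. By Theorem 2, rank $O(L'^2)$ suffices on admissible blocks. The near field and each level then cost $O(h^{-2}L'^2)$. The total is
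$$O\Big(h^{-2}L'^2\big(1+\log\tfrac1{L'h}\big)\Big)=O(NL').\qquad∎$$
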